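\documentclass[11pt]{article}
\usepackage[margin=2.9cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\title{Cocycles on Root Systems and Large Global Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Cr}{\mathsf{C}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\Lt}{\otimes^{\mathbf{L}}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\DeclareMathOperator{\gldim}{gldim}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\tow}{tow}
\DeclareMathOperator{\rad}{rad}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
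\newtheorem{Example}[Theorem]{Example}

\begin{document}
\maketitle

\begin{abstract}
Nonnegative $2$-cocycles on the root system $A_{n-1}$ describe the tiled orders of $n\times n$ matrices. It is a problem going back to Tarsy to bound the global dimension of such an order, when finite, in terms of $n$. The examples in the literature grow linearly. We construct, over every residue field, cocycles for which the global dimension is finite and at least a tower of twos of height proportional to $\log n$.

The same holds for a finite dimensional quotient of the order. This answers the question, recorded by Happel and Zacharia, whether a finite global dimension is bounded by the vector space dimension of the algebra. It is not bounded by any fixed number of iterated exponentials of that dimension.

\bigskip
\noindent 16E10 Homological dimension in associative algebras;\\
16G30 Representations of orders;\\
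17B22 Root systems.
\end{abstract}

\section{Introduction: cocycles, orders and global dimension}
\label{sec:intro}
This paper shows that a finite global dimension can be enormous compared with the size of the ring. The rings in question can be described by the cohomology of root systems, which Knibbeler, Lombardo and Sanders \cite{KLS} introduced in order to study Automorphic Lie Algebras. They multiply the structure constants of a Cartan--Weyl basis by monomials $t^{\omega^2(\alpha,\beta)}$, where $\omega^2$ is a symmetric $2$-cocycle. They prove that every such cocycle has a \emph{model}, that is, a $1$-form $\omega^1$ with
\[
\omega^2(\alpha,\beta)=\dd^1\omega^1(\alpha,\beta)=\omega^1(\alpha)+\omega^1(\beta)-\omega^1(\alpha+\beta)
\]
whenever $\alpha+\beta$ is a root or zero \cite[Theorem 6.4]{KLS}. Here $\omega^1(0)=0$. The models of nonnegative cocycles are the degree functions of Cartan filtrations \cite[Section 7]{KLS}. In type $A$ this description applies to the product of matrices as well as to their commutator.

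\begin{Definition}
Let $\kk$ be a field, $R=\kk[[t]]$, and let $\Phi=\{\varepsilon_i-\varepsilon_j\mid i\ne j\}$ be the root system $A_{n-1}$. Let $\omega^1\in C^1(\Phi,\Z)$ have a nonnegative coboundary, and write $\lambda_{ij}=\omega^1(\varepsilon_i-\varepsilon_j)$. The \emph{tiled order} of $\omega^1$ is the ring
\[
\Lambda=\bigoplus_{i,j}t^{\lambda_{ij}}R\,E_{ij}\ \subset\ M_n(\kk((t))).
\]
\end{Definition}
The structure constants of $\Lambda$ are the monomials $t^{\lambda_{ij}+\lambda_{jl}-\lambda_{il}}$. Thus $\Lambda$ depends only on the cocycle, and by the theorem just quoted every element of $Z^2_+(\Phi,\N_0)$ occurs.

\begin{Example}
For $n=2$ a cocycle is determined by $\lambda_{12}+\lambda_{21}$. The order is hereditary if this number is $0$ or $1$. Otherwise its global dimension is infinite.
\end{Example}

For each $n$ there are only finitely many tiled orders of finite global dimension, up to conjugation \cite{Jat}. Let $T(n)$ be the largest of their global dimensions. Tarsy \cite{Tarsy} conjectured that $T(n)\le n-1$. This was disproved by Fujita \cite{Fuj}, and Jansen and Odenthal \cite{JO} found orders of global dimension $2n-8$ for even $n\ge8$. To our knowledge no superlinear lower bound was known.

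There is a parallel problem for finite dimensional algebras. Schofield \cite{Sch} proved that the finite global dimensions of $\kk$-algebras of dimension at most $d$ have a maximum $g(d)$. Whether $g(d)\le d$ has remained open; see the survey of Happel and Zacharia \cite{HZ}. A linear bound does hold for monomial algebras \cite{IZ}.

Put $\tow(0)=0$ and $\tow(k+1)=2^{\tow(k)}$. The main result, Theorem \ref{thm:main}, shows that for every field there is a constant $c>0$ such that
\[
T(n)\ge\tow(\lfloor c\log n\rfloor),\qquad g(d)\ge\tow(\lfloor c\log d\rfloor)
\]
for all large $n$ and $d$. Models with values in $\{0,1,2\}$ suffice.

The construction can be phrased in terms of root cohomology in two degrees. The ring is a $2$-cocycle on $\Phi$. The modules that have long resolutions are built from poset representations that can be read as $1$-cocycles on a part of $\Phi$, as in the following example.

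\begin{Example}
\label{ex:crown}
The \emph{crown} is the poset $\Cr=\{a,b,c,d\}$ with $a,b<c,d$. No two of the four roots $\varepsilon_p-\varepsilon_q$, $p<q$, add up to a third, so every function from these roots to $\kk^*$ is a $1$-cocycle. Such a function is a representation of $\Cr$ with one dimensional spaces and invertible maps. It extends to a $1$-cocycle on the whole of $A_3$ only if its holonomy around the crown is $1$. Modulo those that extend, the cocycles form a copy of $\kk^*$. For $\Cr^r$ one obtains the torus $(\kk^*)^r$.
\end{Example}

We choose the $2$-cocycle so that passing along a projective resolution moves the points of this torus by monomial maps and subjects them to tests. The resolution continues as long as the tests are passed. It remains to find maps and tests that every point eventually fails, while one point survives for a very long time.

Several ingredients are borrowed. The periodic poset of a tiled order, and its relation to global dimension, are studied by Rump \cite{Rump}. The principle that global dimension is governed by tensor powers of a bimodule comes from the theory of trivial extensions \cite{PR,MY}. We use Beilinson's resolution of the diagonal \cite{Bei}. Long chains of ideals produced by polynomial dynamics appear in \cite{NY,BDSW}, and counters in which each level measures the next are a classical device in complexity theory \cite{Sto}.

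Section \ref{sec:poset} recalls how a cocycle determines $\Tor$ groups. Section \ref{sec:layers} attaches a cocycle to a functor between representations of posets. Sections \ref{sec:diagrams} and \ref{sec:crown} show that correspondences given by monomial equations provide such functors. Section \ref{sec:counter} constructs the correspondences and can be read independently. The main theorem is proved in Section \ref{sec:main}, and the last section lists some open problems.

\section{The periodic poset of a cocycle}
\label{sec:poset}
A representation of a poset $Q$ is a covariant functor from $Q$ to $\kk$-vector spaces, that is, a module over the linear category $\kk Q$. We write $S_x$ for the simple representation at $x$ and $S^x$ for its contravariant counterpart. For finite $Q$, we write $D(Q)$ for the bounded derived category of finite dimensional representations. Degrees are homological. The algebra $\kk Q$ then has finite global dimension, and $D(Q)$ is generated by the $S_x$.

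Let $\omega^1$ be a model with index set $I$, such that $\lambda_{ij}+\lambda_{ji}>0$ for $i\ne j$. Its filtration is recorded by the set
\[
\cP=I\times\Z,\qquad (i,a)\le(j,b)\iff b-a\ge\lambda_{ij}.
\]
Transitivity of this relation is equivalent to $\dd^1\omega^1\ge0$, and $\cP$ is a poset. For $I_0\subset I$ put $e=\sum_{i\in I_0}E_{ii}$ and $A=\Lambda/\Lambda e\Lambda$. Let $\cA$ be the quotient of $\kk\cP$ by the morphisms that factor through $I_0\times\Z$.

\begin{Lemma}
\label{lem:bar}
One has
\[
\gldim\Lambda=\sup\{p\mid \Tor_p^{\kk\cP}(S^y,S_x)\ne0\text{ for some }x,y\}.
\]
If $A$ is finite dimensional, then $\gldim A$ is given by the same formula with $\cA$ in place of $\kk\cP$.
\end{Lemma}
\begin{proof}
Let $\Lambda^\circ$ be the $\kk$-span of the elements $t^aE_{ij}$, $a\ge\lambda_{ij}$. Then $\Lambda^\circ=B\oplus J$, where $B$ is spanned by the $E_{ii}$ and the ideal $J$ by the other basis elements. The ring $\Lambda=R\otimes_{\kk[t]}\Lambda^\circ$ is noetherian and semiperfect, with radical $RJ$. Hence its global dimension is the supremum of the $p$ with $\Tor_p^\Lambda(B,B)\neq0$. By flat base change this group equals $\Tor_p^{\Lambda^\circ}(B,B)$, since $t$ acts on the latter by zero.

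The bar complex $J\otimes_B\cdots\otimes_BJ$ has as a basis the chains $x_0<\cdots<x_p$ in $\cP$, up to translation. Its differential omits inner terms. The chains with fixed end points $x$ and $y$ form the bar complex for $\Tor^{\kk\cP}(S^y,S_x)$. For $A$ the argument is the same, using the chains all of whose steps are nonzero in $\cA$.
\end{proof}

\section{Layered cocycles}
\label{sec:layers}
In this section we write down a model whose resolutions iterate a prescribed functor.

\begin{Definition}
A \emph{span} consists of finite posets $Q$ and $E$, monotone maps $g,f:E\to Q$, and an upward closed subset $U\subset E$. It defines functors
\[
F_0:D(Q)\to D(E),\qquad F_1:D(E)\to D(Q),\qquad \Theta=F_1F_0.
\]
Here $F_0V(w)=V(g(w))$ for $w\notin U$ and $F_0V(w)=0$ for $w\in U$. The functor $F_1$ is the derived left Kan extension along $f$. Thus $F_1W(q)$ is the homotopy colimit of $W$ over $\{w\mid f(w)\le q\}$.
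\end{Definition}

Adjoin a greatest element, called the top, to $Q$ and to $E$, and denote the results by $Q^+$ and $E^+$. Define monotone maps $f^+,g^+:E^+\to Q^+$ as follows. Both preserve the top, $f^+=f$ on $E$, $g^+=g$ on $E\setminus U$, and $g^+$ sends $U$ to the top. On the index set $I=Q^+\sqcup E^+$ define a $1$-form by
\begin{equation}
\label{eq:model}
\begin{array}{l|l}
i,j\text{ both in }Q^+\text{ or both in }E^+&\lambda_{ij}=0\text{ if }i\le j,\text{ and }1\text{ otherwise},\\
i\in Q^+,\ j\in E^+&\lambda_{ij}=0\text{ if }i\le g^+(j),\text{ and }1\text{ otherwise},\\
i\in E^+,\ j\in Q^+&\lambda_{ij}=1\text{ if }f^+(i)\le j,\text{ and }2\text{ otherwise}.
\end{array}
\end{equation}
The set $\cP$ is the union of the \emph{layers} $L_{2a}=Q^+\times\{a\}$ and $L_{2a+1}=E^+\times\{a\}$. Each layer carries its given order. Consecutive layers are compared by $i\le g^+(j)$ or by $f^+(i)\le j$. Every element of $L_m$ is below every element of $L_{m'}$ when $m'\ge m+2$. This relation is transitive because $f^+$ and $g^+$ are monotone. Hence (\ref{eq:model}) has a nonnegative coboundary.

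Let $I_0$ consist of the two tops. A morphism from $L_m$ to $L_{m'}$ with $m'\ge m+2$ factors through the top of $L_m$. The morphisms that survive in $\cA$ are therefore the relations inside $Q$, the relations inside $E$, the relations $q\le g(w)$ with $w\notin U$, and the relations $f(w)\le q$. In particular
\begin{equation}
\label{eq:schurian}
\dim E_{ii}AE_{jj}\le1\quad\text{for all }i,j.
\end{equation}

\begin{Lemma}
\label{lem:layers}
If $\Theta^{N}\ne0$ and $\Theta^{N'}=0$ for some $N,N'$, then $\gldim\Lambda$ and $\gldim A$ are finite and at least $2N$.
\end{Lemma}
\begin{proof}
Put $F_m=F_0$ for even $m$ and $F_m=F_1$ for odd $m$. Let $V$ be a bounded complex of representations of $L_m$ that is acyclic at the top. We identify it with an object of $D(Q)$ or $D(E)$, and extend it by zero to $\cP$. Consider
\[
\operatorname{Ind}V=\kk\cP\Lt_{\kk L_m}V.
\]
It is zero on the layers before $L_m$ and equals $V$ on $L_m$. At an element that lies above all of $L_m$, its value is the homotopy colimit of $V$ over $L_m$. This is the value of $V$ at the top, so it is acyclic. This applies to all layers after $L_{m+1}$, to the top of $L_{m+1}$, and, for even $m$, to the elements of $U$. It follows that the restriction of $\operatorname{Ind}V$ to $L_{m+1}$ is $F_mV$, and that there is a distinguished triangle
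\[
F_mV\longrightarrow\operatorname{Ind}V\longrightarrow V\longrightarrow F_mV[1],
\]
in which $F_mV$ is supported on $L_{m+1}$.

Now $S^y\Lt_{\kk\cP}\operatorname{Ind}V$ is zero for $y\notin L_m$, and equals $S^y\Lt_{\kk L_m}V$ for $y\in L_m$. Moreover $S^y\Lt_{\kk\cP}V=0$ if $y$ lies in a layer before $L_m$. By induction on $s\ge0$ we obtain
\begin{equation}
\label{eq:tor}
S^y\Lt_{\kk\cP}V\simeq\big(S^y\Lt_{\kk L_{m+s}}F_{m+s-1}\cdots F_mV\big)[s],\qquad y\in L_{m+s}.
\end{equation}
The same proof gives (\ref{eq:tor}) for $\cA$, with the tops removed from the layers. In that case $\operatorname{Ind}V$ is zero after $L_{m+1}$, and the list of morphisms of $\cA$ shows that it is $F_mV$ on $L_{m+1}$.

Take $V=S_x$, where $x$ is not a top. The right hand side of (\ref{eq:tor}) is always bounded, and it vanishes for $s>2N'$. Up to translation there are finitely many $x$. So the groups $\Tor_p(S^y,S_x)$ vanish for all $p$ beyond a common bound, and $\gldim A<\infty$ by Lemma \ref{lem:bar}.

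For $\Lambda$ we must also treat the tops. Let $P_m$ be the projective representation of $\cP$ generated at the top of $L_m$. Then $P_{m+1}\subset\rad P_m$. The quotient is supported on $L_{m+1}\cup L_{m+2}$ and vanishes at both tops. It is therefore a finite extension of simples already treated. Hence the $\Tor$ groups of $P_m/\rad P_m$ vanish in high degrees too, and $\gldim\Lambda<\infty$.

Finally, $\Theta^NS_x\ne0$ for some $x\in Q$, and this complex lies in nonnegative degrees. Let $y$ be minimal in the support of its homology. Then $S^y\Lt\Theta^NS_x\ne0$. Formula (\ref{eq:tor}) with $m=0$ and $s=2N$ gives a nonzero $\Tor_p$ with $p\ge2N$, both for $\kk\cP$ and for $\cA$.
\end{proof}

\section{Diagrams of posets}
\label{sec:diagrams}
We next describe a supply of spans for which $\Theta$ can be computed. The homology of a poset is that of its order complex, with coefficients in $\kk$.

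\begin{Definition}
A \emph{diagram} over a finite poset $Q$ is a functor $Z$ from $Q^{\mathrm{op}}\times Q$ to finite posets, together with upward closed subsets $Z'(p,q)\subset Z(p,q)$. We require the structure maps to send $Z'$ into $Z'$ and $Z\setminus Z'$ into $Z\setminus Z'$. The relative chains $C_*(Z,Z')$ form a complex of $\kk Q$-bimodules.
\end{Definition}

The disjoint union of two diagrams over $Q$ has the direct sum of their homologies. Diagrams over $Q_1$ and $Q_2$ have a product
\[
(Z_1\times Z_2,\ Z_1'\times Z_2\cup Z_1\times Z_2')
\]
over $Q_1\times Q_2$. By the K\"unneth formula its homology is the tensor product of their homologies.

\begin{Lemma}
\label{lem:diagram}
For each diagram over $Q$ there is a span with $|E|=\sum_{p,q}|Z(p,q)|$ and
\[
\Theta\simeq C_*(Z,Z')\Lt_{\kk Q}-.
\]
\end{Lemma}
\begin{proof}
Let $E$ be the set of triples $(p,q,\xi)$ with $\xi\in Z(p,q)$. Declare $(p,q,\xi)\le(p',q',\xi')$ if $p\le p'$, $q\le q'$, and the image of $\xi$ in $Z(p,q')$ is less than or equal to the image of $\xi'$. This is a partial order. Let $g$ and $f$ be the projections to $p$ and to $q$, and let $U$ consist of the triples with $\xi\in Z'$. It is upward closed.

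We compute homotopy colimits by chains. Then $\Theta$ is the derived tensor product with the complex of bimodules
\[
(p,q)\longmapsto C_*\big(E(p,q),\,E(p,q)\cap U\big),\qquad E(p,q)=\{w\mid p\le g(w),\ f(w)\le q\}.
\]
Let $\rho:E(p,q)\to Z(p,q)$ send $(p',q',\xi)$ to the image of $\xi$. This map is monotone and natural in $(p,q)$. It has the section $\sigma(\xi)=(p,q,\xi)$. Let $h$ send $(p',q',\xi)$ to $(p',q,\bar\xi)$, where $\bar\xi$ is the image of $\xi$ in $Z(p',q)$. Then $h$ is monotone and
\[
w\le h(w)\ge\sigma\rho(w).
\]
All these maps respect the distinguished subsets, and comparable monotone maps are homotopic. So $\rho$ is a homotopy equivalence of pairs, and it induces a quasi-isomorphism of complexes of bimodules.
\end{proof}

\section{Cocycles on a product of crowns}
\label{sec:crown}
In this section $\kk$ is algebraically closed, $Q=\Cr^r$ and $X=(\PP^1)^r$. The variety $X$ compactifies the torus of Example \ref{ex:crown}. We show that correspondences on $X$ act on $D(Q)$, and that monomial ones come from diagrams.

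\subsection{Correspondences}
On $\PP^1$, with coordinates $X_0,X_1$, put $\mathcal L_a=\mathcal L_b=\mathcal L_c=\cO$ and $\mathcal L_d=\cO(1)$. Let $a<c$ and $b<c$ act by the identity, $a<d$ by $X_0$, and $b<d$ by $X_1$. External products give a functor $q\mapsto\mathcal L_q$ from $Q$ to line bundles on $X$, whose structure maps are monomials. Define functors between $D(Q)$ and $D^b(X)$ by
\[
\Psi(V)=\mathcal L^\vee\Lt_{\kk Q}V,\qquad \Sigma(\cF)(q)=\RG(X,\cF\otimes\mathcal L_q).
\]
The functor $\Sigma$ sends the points of the torus to the $1$-cocycles of Example \ref{ex:crown}.

\begin{Lemma}
\label{lem:diagonal}
$\Psi\Sigma\simeq\mathrm{id}$.
\end{Lemma}
\begin{proof}
The functor $\Psi\Sigma$ is the integral transform whose kernel is the derived tensor product, over $\kk Q$, of the pullbacks of $\mathcal L$ and $\mathcal L^\vee$ to $X\times X$. We must show that evaluation identifies this kernel with $\cO_\Delta$. By taking products we may assume $r=1$. Then $\kk Q$ is the path algebra of a quiver with four arrows, and the kernel is
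\[
\bigoplus_{p<q}\mathcal L_p\boxtimes\mathcal L_q^\vee\longrightarrow\bigoplus_q\mathcal L_q\boxtimes\mathcal L_q^\vee.
\]
Cancel the summands for $a<c$ and $b<c$ against those for $a$ and $b$. What remains is
\[
(\cO\boxtimes\cO(-1))^2\longrightarrow(\cO\boxtimes\cO)\oplus(\cO(1)\boxtimes\cO(-1)),
\qquad\begin{pmatrix}-Y_0&-Y_1\\X_0&X_1\end{pmatrix},
\]
where $Y_0,Y_1$ are the coordinates on the second factor. The determinant is the equation of the diagonal, and the matrix vanishes nowhere. So the map is injective and its cokernel is a line bundle on the diagonal. Evaluation maps the cokernel onto $\cO_\Delta$, hence isomorphically.
\end{proof}

Call a coherent sheaf $K$ on $X\times X$ \emph{positive} if the sheaves $K\otimes(\mathcal L_p^\vee\boxtimes\mathcal L_q)$ have no higher cohomology. It then defines a bimodule
\[
M_K(p,q)=H^0\big(X\times X,K\otimes(\mathcal L_p^\vee\boxtimes\mathcal L_q)\big).
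\]
Let $K_\tau$ be finitely many positive sheaves, with supports $\Gamma_\tau$. A \emph{run} of length $N$ is a sequence of closed points $s_0,\dots,s_N$, together with labels $\tau_1,\dots,\tau_N$, such that $(s_{i-1},s_i)\in\Gamma_{\tau_i}$. It is \emph{determined} if each $s_i$ is the only point $s$ with $(s_{i-1},s)\in\Gamma_{\tau_i}$.

\begin{Lemma}
\label{lem:runs}
Let $G$ be the functor $\bigoplus_\tau M_{K_\tau}\Lt_{\kk Q}-$. If there is no run of length $N'$, then $G^{N'}=0$. If there is a determined run of length $N$, then $G^N\ne0$.
\end{Lemma}
\begin{proof}
Let $H_\tau$ be the integral transform with kernel $K_\tau$, and let $H=\bigoplus H_\tau$. The projection formula and positivity give $G\simeq\Sigma H\Psi$. By Lemma \ref{lem:diagonal},
\[
G^N\simeq\Sigma H^N\Psi,\qquad H^N\simeq\Psi G^N\Sigma.
\]
So $G^N=0$ if and only if $H^N=0$.

Each point of the support of $H_\tau\cF$ is related by $\Gamma_\tau$ to a point of the support of $\cF$. This proves the first statement. For the second, suppose that $\cF\ne0$ is supported at $s_{i-1}$. The derived tensor product of $K_{\tau_i}$ with the pullback of $\cF$ is nonzero by Nakayama's lemma, and it is supported at $(s_{i-1},s_i)$. Hence $H_{\tau_i}\cF$ is nonzero and supported at $s_i$. Starting from the skyscraper sheaf at $s_0$, we find a nonzero summand of its image under $H^N$.
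\end{proof}

\subsection{Monomial equations}
A closed subscheme of $X\times X$ is called \emph{monomial} if it is defined by equations $m=m'$, where $m$ and $m'$ are monomials of the same multidegree in the homogeneous coordinates. We write $\cO(D)$ for $\cO(D,\dots,D)$.

\begin{Lemma}
\label{lem:monomial}
Let $\Gamma$ be monomial. The following statements hold for all large $D$.
\begin{enumerate}
\item The sheaf $K=\cO_\Gamma(D)$ is positive, and there is a diagram whose homology is $M_K$, placed in degree $0$.
\item Suppose that further monomial equations cut out an open and closed subscheme $\Gamma'$ of $\Gamma$, with complement $\Gamma''$. Then $K=\cO_{\Gamma''}(D)$ is positive, and there is a diagram whose homology is $M_K$, placed in degree $1$.
\end{enumerate}
\end{Lemma}
\begin{proof}
The multigraded ring defined by the equations of $\Gamma$ is a semigroup algebra. It has as a basis the classes of monomials under the congruence that the equations generate. Only finitely many line bundles $\mathcal L_p^\vee\boxtimes\mathcal L_q$ occur. By Serre's theorems, for large $D$ the sheaf $\cO_\Gamma(D)$ is positive, and its bimodule at $(p,q)$ is the graded piece of this ring of the corresponding multidegree. Let $W(p,q)$ be the set of classes in that piece. The structure maps are multiplications by monomials, so $W$ is a functor to sets. Regard it as a diagram of discrete posets with $Z'=\emptyset$. This proves the first statement.

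For the second, define $W'$ in the same way from the equations of $\Gamma'$. There is a natural surjection $\psi:W\to W'$. Since $\cO_\Gamma=\cO_{\Gamma'}\oplus\cO_{\Gamma''}$, the sheaf $K$ is positive and $M_K=\ker(\kk W\to\kk W')$. Let $Z'$ be a second copy of $W$. Order $Z=W\sqcup W'\sqcup Z'$ by placing each $\xi\in W$ below $\psi(\xi)$ and below its own copy in $Z'$. The components of the order complex are trees, indexed by $W'$. The exact sequence of the pair shows that $H_*(Z,Z')$ is the kernel above, in degree $1$.
\end{proof}

\section{A nested counter}
\label{sec:counter}
Let $\kk$ be algebraically closed. Put $\ell=2$ if the characteristic is not $2$, and $\ell=3$ if it is. A \emph{level} is a copy of $(\PP^1)^4$ with affine coordinates $(z,v,x,u)$. We use the following relations between a point and its successor $(z',v',x',u')$. Each equation is to be homogenised by clearing denominators.
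\[
\begin{array}{l|llll|l}
\text{wait}_\epsilon\ (\epsilon=0,1)&z'=z&v'=v^\ell&x'=x&u'=u^2z^\epsilon&\\
\text{advance}&z'=z&v'=z&x'=xz&u'=1&u=x,\quad v^\ell=1,\quad v\ne1\\
\text{reset}&z'=z&v'=z&x'=1&u'=1&
\end{array}
\]
The two waits and the reset are monomial. Since $\ell$ is invertible, the advance has the form $\Gamma''$ of Lemma \ref{lem:monomial}, with $v=1$ as the further equation. If $z\in\kk^*$, then under each of these relations a point has at most one successor.

\begin{Definition}
Take $k$ levels, so that $X=(\PP^1)^{4k}$. A \emph{transition of type $j$}, where $1\le j\le k$, is a product of these relations which resets the levels below $j$, advances level $j$, and applies one of the two waits to each level above $j$.
\end{Definition}
There are fewer than $2^k$ transitions, and runs are now taken with respect to them. The idea is that the levels below $j$ serve as a clock for level $j$. While level $j$ waits, $v$ checks that $z$ is a root of unity of large order, and $u$ checks that $x$ is a small power of $z$.

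\begin{Lemma}
\label{lem:bounded}
The length of all runs is bounded.
\end{Lemma}
\begin{proof}
Put $b_0=0$ and $b_j=(2^{b_{j-1}}+2)(b_{j-1}+1)$. We show by induction that a run using only types at most $j$ has length at most $b_j$. Such a run never resets level $j$. Suppose that it has $s\ge2$ steps of type $j$. We follow the coordinates of level $j$, of which $z\in\PP^1$ is constant.

After a step of type $j$ we have $v=z$ and $u=1$. Suppose that the next step of type $j$ comes after $h$ other steps, so that $h\le b_{j-1}$. At that moment $v=z^{\ell^h}$, and $v$ must be a primitive $\ell$-th root of unity. Hence $z$ lies in $\kk^*$ and has order exactly $\ell^{h+1}$. In particular $h$ is the same for all pairs of consecutive steps of type $j$. At the same moment $u$ lies in the set
\[
S=\{z^a\mid0\le a<2^h\},
\]
and $x=u$.

The values of $x$ tested at the second and later steps of type $j$ are therefore elements of $S$ of the form $x_1,x_1z,\dots,x_1z^{s-2}$. The order of $z$ exceeds $|S|=2^h$, so $s-1\le2^h$. The whole run has length at most $s+(s+1)b_{j-1}\le b_j$.
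\end{proof}

\begin{Lemma}
\label{lem:long}
Put $N_0=0$ and $N_j=2^{N_{j-1}}(N_{j-1}+1)$. There is a determined run of length $N_k$, and $N_k\ge\tow(k)$.
\end{Lemma}
\begin{proof}
Let $\zeta_j$ be a root of unity of order $\ell^{N_{j-1}+1}$, and call level $j$ \emph{fresh} if it is at $(\zeta_j,\zeta_j,1,1)$. We claim that from any point of the torus whose levels $1,\dots,j$ are fresh there is a run of length $N_j$, using types at most $j$, in which the waits above level $j$ can be prescribed at will. For $j=0$ there is nothing to prove.

Let $0\le a<2^{N_{j-1}}$. Suppose that level $j$ is at $(\zeta_j,\zeta_j,\zeta_j^a,1)$ and that the lower levels are fresh. Perform the run for $j-1$. For the waits of level $j$ take the $N_{j-1}$ binary digits of $a$, most significant first. Then $u=\zeta_j^a=x$, and $v$ is a primitive $\ell$-th root of unity. So a step of type $j$ is possible. It makes the lower levels fresh again and replaces $a$ by $a+1$. Doing this for each $a$ in turn proves the claim.

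The run stays in the torus, so it is determined. The inequality follows from $N_j\ge2^{N_{j-1}}$.
\end{proof}

\begin{Example}
The first values are $N_1=1$, $N_2=4$, $N_3=80$ and $N_4=81\cdot2^{80}$.
\end{Example}

\section{Cocycles of large global dimension}
\label{sec:main}
\begin{Theorem}
\label{thm:main}
For every field $\kk$ there is a constant $C$ with the following property. For each $k\ge1$ there are an integer $n\le C^k$ and a cocycle in $Z^2_+(A_{n-1},\N_0)$, having a model with values in $\{0,1,2\}$, such that:
\begin{enumerate}
\item its tiled order $\Lambda$ over $\kk[[t]]$ satisfies $2\tow(k)\le\gldim\Lambda<\infty$;
\item for some idempotent $e$, the algebra $A=\Lambda/\Lambda e\Lambda$ satisfies $\dim A\le n^2$ and $2\tow(k)\le\gldim A<\infty$.
\end{enumerate}
In particular, there is a constant $c>0$ with $T(n)\ge\tow(\lfloor c\log n\rfloor)$ and $g(d)\ge\tow(\lfloor c\log d\rfloor)$ for all large $n$ and $d$.
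\end{Theorem}
\begin{proof}
The homology of the bar complexes in Lemma \ref{lem:bar} commutes with field extensions. So we may assume that $\kk$ is algebraically closed.

Apply Lemma \ref{lem:monomial}, with $r=4$ and one value of $D$, to the four relations on a single level. This gives four positive sheaves and four diagrams over $\Cr^4$. Let $c_0$ bound the sizes of all the posets in these diagrams. None of this depends on $k$.

Now let $Q=(\Cr^4)^k$. For each transition $\tau$, let $K_\tau$ be the external product of the sheaves of its $k$ relations, and let $Z_\tau$ be the product of their diagrams. By the K\"unneth formula $K_\tau$ is positive, and the homology of $Z_\tau$ is $M_{K_\tau}$. It lies in degree $1$, because $\tau$ contains exactly one advance.

Apply Lemma \ref{lem:diagram} to the disjoint union of the $Z_\tau$. A complex with homology in a single degree is isomorphic to that homology in the derived category. Hence the resulting span has $\Theta\simeq G[1]$, with $G$ as in Lemma \ref{lem:runs}. By Lemmas \ref{lem:runs}, \ref{lem:bounded} and \ref{lem:long}, the functor $\Theta$ is nilpotent and $\Theta^{N_k}\ne0$. Take the model (\ref{eq:model}) of this span. Lemma \ref{lem:layers} shows that $\Lambda$ and $A$ have finite global dimension, at least $2N_k$.

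For the size we have $|Q|=256^k$ and $|E|\le256^{2k}\,2^kc_0^k$. So $n=|Q|+|E|+2\le C^k$ for a suitable $C$, and $\dim A\le n^2$ by (\ref{eq:schurian}).

Repeating an index replaces a tiled order by a Morita equivalent one, so $T$ is nondecreasing. The function $g$ is nondecreasing by definition. This gives the last statement.
\end{proof}

The algebra $\Lambda/t\Lambda$ is the contraction of $M_n(\kk)$ defined by the cocycle, in the sense of \cite[Section 7]{KLS}. A product of two matrix units is kept where the cocycle vanishes, and is replaced by zero elsewhere.

\begin{Corollary}
For the cocycles of Theorem \ref{thm:main}, the $n^2$-dimensional algebra $\Lambda/t\Lambda$ has a finitely generated module whose projective dimension is finite and at least $\tow(k)$.
\end{Corollary}
\begin{proof}
The $\Lambda$-module $\rad\Lambda$ is free over $R$ and has projective dimension $\gldim\Lambda-1$. Its minimal projective resolution remains exact and minimal modulo $t$.
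\end{proof}

\section{Conclusions}
A nonnegative cocycle on $A_{n-1}$ is a small combinatorial object, yet the resolutions over its order can carry out a long computation on the cohomology of a part of the root system. It follows that neither $T(n)$ nor $g(d)$ is bounded by any fixed number of iterated exponentials. In particular the inequality $\gldim A\le\dim A$ fails over every field for algebras of finite global dimension, even for those satisfying (\ref{eq:schurian}).

We have not determined the true growth of $T$ and $g$. Our examples have a tower type upper bound as well, by Lemma \ref{lem:bounded}, and it would be interesting to know whether these functions are bounded by a primitive recursive function, or by any computable one. We have also made no attempt to keep $C$ small, and the least dimension of an algebra with $\dim A<\gldim A<\infty$ is unknown. Finally, the number of simple modules in our examples grows with $k$. One may ask how large a finite global dimension can be, in terms of $\dim A$, when there are only two.

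\end{document}
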